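\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\H{\mathcal H}
\def\G{\mathcal G}
\def\p{\partial}
\def\pb{\bar\partial}
\def\uS{\underline S}
\def\tom{\tilde\omega}
\def\tnu{\tilde\nu}
\def\tpsi{\tilde\psi}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{K-energy, non-collapsing, and existence of constant scalar curvature K\"ahler degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that if the K-energy of a polarized manifold is bounded below, then a minimizing sequence converges smoothly, with no loss of volume, to a constant scalar curvature K\"ahler metric on an at most countable union of quasi-projective varieties. This is the existence half of the Kempf--Ness theorem for semi-stable orbits, for an arbitrary polarization. The key point is that almost minimizers of the K-energy cannot collapse. Nothing is assumed about curvature, diameter or Sobolev constants.
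\end{abstract}

\tableofcontents

\section{Introduction}
Let a compact group $G$ act linearly on a projective manifold, and suppose that the Kempf--Ness function of a $G^{\C}$-orbit is bounded below, so that the orbit is semi-stable. The Kempf--Ness theorem then makes two assertions.

\smallskip
(1). The closure of the orbit contains a zero of the moment map, reached by minimizing the Kempf--Ness function.

(2). This zero is unique up to the action of $G$.
\smallskip

In the picture of Fujiki and Donaldson (\cite{D1}), a polarized manifold $(X,L)$ plays the role of the orbit and the Mabuchi K-energy $E$ that of the Kempf--Ness function. The zeroes of the moment map are the cscK (constant scalar curvature K\"ahler) metrics. Chen and Sun (\cite{CS}) proved (2) for limits which are smooth and compact. Such a limit, when it exists, also forces $E$ to be bounded below (\cite{CS}, \cite{Sz}, \cite{To}).

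In finite dimensions (1) comes from compactness of the ambient space. For K\"ahler metrics it is known when $X$ is Fano and $L=-K_X$. A K-semistable Fano manifold degenerates to a K\"ahler--Einstein variety, by the solution of the Yau--Tian--Donaldson conjecture in that case (\cite{CDS}, \cite{Ti}, \cite{DS}, \cite{Li}). There a positive lower bound on the Ricci curvature rules out collapsing from the start. For a general polarization there is no such bound, the diameter can tend to infinity, and the manifold can break into pieces. Compactness theorems such as that of \cite{ZZ} take non-collapsing as a hypothesis. Tian and Zhang (\cite{TZ}) have recently asked what geometry survives in this generality, and have worked out examples.

In this paper we prove (1) for every polarized manifold. Let $n=\dim X$, and let $\uS$ be the average scalar curvature of the class $c_1(L)$.

\begin{thm}\label{main}
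Suppose the K-energy of $(X,L)$ is bounded below. Then there are K\"ahler metrics $\omega_i\in c_1(L)$ with $E(\omega_i)\to\inf E$, and an $n$-dimensional K\"ahler manifold $(Y,\omega_Y)$, such that:
\begin{enumerate}
\item $Y$ has at most countably many components, and each is a smooth quasi-projective variety;
\item $\omega_Y$ has constant scalar curvature $\uS$, and $\int_Y\omega_Y^n=L^n$;
\item for every open set $U\Subset Y$ and all large $i$ there is a holomorphic embedding $f_i:U\to X$, and $f_i^*\omega_i\to\omega_Y$ in $C^\infty$.
\end{enumerate}
\end{thm}

The $\omega_i$ can be extracted from any sequence of metrics $\omega_\epsilon$, $\epsilon\to0$, on Chen's continuity path (\ref{path}). The heart of the theorem is the equality of volumes. It follows from a statement about all almost minimizers.

\begin{thm}[No collapsing]\label{nc}
Suppose the K-energy of $(X,L)$ is bounded below, and let $\eta>0$. There are $\delta,c>0$ and a very ample line bundle $H$ with the following property. For every K\"ahler metric $\omega\in c_1(L)$ with $E(\omega)\le\inf E+\delta$ there is a finite morphism $\pi:X\to\P^n$ with $\pi^*\mathcal O(1)=H$, such that
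$$(\pi^*\omega_{FS})^n\ge c\,\omega^n$$
outside a set of $\omega^n$-measure at most $\eta L^n$.
\end{thm}

\begin{cor}\label{cor}
Suppose the K-energy is bounded below, and let $\eta>0$. There is $r>0$ such that, for all small $\epsilon$, the metric $\omega_\epsilon$ has injectivity radius at least $r$ and curvature at most $r^{-2}$ outside a set of volume $\eta$.
\end{cor}

\begin{rmk}
It is natural to allow several components. For a fivefold of J.~Liu, it is shown in \cite[\S3]{TZ} that $E$ is bounded below and that a minimizing sequence splits into two complete cscK manifolds with cusps. Our hypothesis is strictly stronger than K-semistability: in \cite[\S4]{TZ} there is a K-semistable toric surface on which $E$ decreases logarithmically along a geodesic ray.
\end{rmk}

\begin{rmk}
The metric $\omega_Y$ is in general incomplete, since we remove hypersurfaces freely. We do not describe its singularities, and we do not prove that it is unique. The K-energy tends to its infimum along any Calabi flow that exists for all time (\cite{BDL}), so Theorem \ref{nc} applies to such a flow at all large times.
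\end{rmk}

The proof of Theorem \ref{nc} is a convexity argument. We fix one almost minimizer and join it by a geodesic to an arbitrary one. Along the geodesic we construct a \emph{bounded} perturbation of $E$ which is still convex and which detects the collapsed part. Since $E$ is almost constant, there is little collapsing at a small but definite time. A second convex functional carries this information to the far endpoint.

Both functionals are modelled on the truncated entropy of Berman and Berndtsson (\cite{BB}). To measure collapsing we use twisted K\"ahler--Einstein metrics on $K_X+\beta L$, which also underlie the quantized K-energy of Darvas and Zhang (\cite{DZ}). These have Ricci curvature bounded below, so the charts of Liu and Sz\'ekelyhidi (\cite{LS}) are available. The regularity of the limit rests on the methods of Chen and Cheng (\cite{CC1}, \cite{CC2}).

The paper is arranged as follows. Section 2 collects the convexity and positivity results that we use. In Section 3 we compare an almost minimizer with its adjoint metric. Section 4 treats peak functions and sections, and Section 5 contains the two convexity arguments. In Section 6 we take limits along the continuity path. The main theorems are proved in Section 7, and Section 8 lists some problems. Two technical lemmas are proved in the appendix.

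\section{The space of K\"ahler metrics}
We put $K=K_X$ and $dd^c=\frac{\sqrt{-1}}{2\pi}\p\pb$. Metrics on line bundles are written additively, so $|s|^2_\phi=|s|^2e^{-\phi}$, with curvature $dd^c\phi$. A metric $\psi$ on $K$ is the same as a volume form $\nu=e^\psi$, and $\Ric(\nu)=-dd^c\log\nu$. For a K\"ahler form $\omega$ we put $\Delta=\tr_\omega dd^c$ and $S=\tr_\omega\Ric(\omega^n)$. The symbol $C_n$ denotes constants depending only on $n$.

Let $\H$ be the space of smooth metrics $\phi$ on $L$ with $\omega_\phi=dd^c\phi>0$, and let $\mu_\phi=\omega_\phi^n/L^n$. For a closed real $(1,1)$-form $\chi$, the functionals $E$ and $J_\chi$ are defined up to constants by
$$dE_\phi(u)=-\int_Xu\,(S-\uS)\,\mu_\phi,\qquad (dJ_\chi)_\phi(u)=\int_Xu\,(\tr_{\omega_\phi}\chi-\underline\chi)\,\mu_\phi,$$
where $\underline\chi$ is the average of the trace. If $\chi=\omega_\phi$, then $\phi$ minimizes $J_\chi$. For any smooth positive volume form $\nu$,
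\begin{equation}\label{chen}
E(\phi)=\int_X\log\frac{\mu_\phi}{\nu}\,\mu_\phi-J_{\Ric(\nu)}(\phi)+\text{const}.
\end{equation}
From now on we assume that $\inf_\H E>-\infty$.

Let $\Sigma=\{0<\operatorname{Re}z<1\}\subset\C$ and $t=\operatorname{Re}z$. A family of metrics parametrized by $t\in[0,1]$ is called \emph{psh} if it is plurisubharmonic on $\Sigma\times X$. The geodesic $\phi_t$ joining $\phi_0,\phi_1\in\H$ is the largest psh family with these endpoints. By \cite{Ch1} it is $C^1$, the current $dd^c\phi$ has bounded coefficients, and $(dd^c\phi)^{n+1}=0$. It is a uniform limit of smooth strictly psh families with the same endpoints. Along a geodesic $J_\chi$ is convex if $\chi>0$ (\cite{Ch2}), and $E$, defined by (\ref{chen}), is continuous and convex on $[0,1]$ (\cite{BB}). We write $\mu_t=\mu_{\phi_t}$.

The next lemma is essentially contained in \cite[\S3]{BB}, where it serves as an approximation device. For us the freedom to choose $\Psi$ is the point.

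\begin{lem}\label{convex}
Let $\phi_t$ be a geodesic, $\beta>0$ an integer, and $\Psi_t$ a continuous psh family of metrics on $K+\beta L$. Then
$$G(t)=E(\phi_t)+\int_X\log^+\Big(\frac{e^{\Psi_t-\beta\phi_t}}{\mu_t}\Big)\mu_t$$
is continuous and convex on $[0,1]$.
\end{lem}

\begin{proof}
The function $G$ is obtained from (\ref{chen}) by replacing $\log\mu_t$ with the bounded metric $\Xi=\max(\log\mu_t,\Psi_t-\beta\phi_t)$ on $K$. By \cite[\S3]{BB}, the distribution $G''$ is a positive multiple of the push-forward of $dd^c\Xi\wedge(dd^c\phi)^n$.

On a coordinate ball let $b_k$ be the normalized Bergman measure of $k\phi_t$. Then $\log b_k+k\phi$ is psh, and $b_k\to\mu_t$ in $L^1_{loc}$ with locally uniform upper bounds (\cite[\S\S2--3]{BB}). Put $\Xi_k=\max(\log b_k,\Psi-\beta\phi)$. For $k\ge\beta$ the function $\Xi_k+k\phi$ is psh, so $dd^c\Xi_k\wedge(dd^c\phi)^n\ge-k(dd^c\phi)^{n+1}=0$. Letting $k\to\infty$ gives $G''\geq0$.

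Since $E(\phi_t)$ is continuous, so is the entropy term in (\ref{chen}). The densities of $\mu_t$ are uniformly bounded and weakly continuous in $t$, and $x\log x$ is uniformly convex on bounded intervals. Hence they are continuous in $L^2$, and $G$ is continuous.
\end{proof}

Our psh families come from the following known results.

\begin{thm}\label{pos}
Let $F$ be a line bundle with $K+F$ ample, and $\xi_t$ a smooth strictly psh family of metrics on $F$.
\begin{enumerate}
\item (\cite{Sc}, \cite{Pa}) The solutions of $(dd^c\psi_t)^n=e^{\psi_t-\xi_t}$ form a psh family of metrics on $K+F$.
\item (\cite{BP}) For $l\ge1$, the following family is psh:
$$\sup\Big\{\log|s|^2:\ s\in H^0(l(K+F)),\ \int_X|s|^{2/l}e^{-\xi_t}\le1\Big\}.$$
\item (\cite{Be}) The norms $\int_X|s|^2e^{-\xi_t}$ make $\Sigma\times H^0(K+F)$ a Griffiths semi-positive bundle.
\end{enumerate}
\end{thm}

Part (1) also holds if $\xi$ is only continuous and strictly psh, and then $\psi$ is continuous. Indeed $\xi$ is a uniform limit of smooth strictly psh metrics by Richberg's theorem, and by the comparison principle $\xi_t\mapsto\psi_t$ is $1$-Lipschitz in the uniform norm.

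\section{The adjoint metric of an almost minimizer}
Let $\beta$ be so large that $A=K+\beta L$ is very ample. For $\phi\in\H$, the Aubin--Yau theorem gives a unique smooth positively curved metric $\psi=\psi(\phi)$ on $A$ with
$$\nu_\phi:=\frac{(dd^c\psi)^n}{A^n}=e^{\psi-\beta\phi}.$$
Thus $\nu_\phi$ is a probability measure, and $\Ric(\nu_\phi)=\beta\omega_\phi-dd^c\psi$. The map $\phi\mapsto\psi$ is $\beta$-Lipschitz in the uniform norm, so $\nu_\phi$ is also defined at the points of a geodesic.

\begin{prop}\label{good}
There are numbers $\epsilon_\beta$, tending to $0$ as $\beta\to\infty$, such that
$$\int_X(\nu_\phi-\mu_\phi)_+\le\epsilon_\beta+\sqrt{2(E(\phi)-\inf E)}$$
whenever $\phi$ lies in $\H$ or on a geodesic between points of $\H$.
\end{prop}

The competitor in the proof is a smooth version of the envelopes of subsolutions studied in \cite{GLZ}.

\begin{proof}
First let $\phi\in\H$. Write $\nu=\nu_\phi$, $\mu_\phi=f\nu$ and $\theta=\beta^{-1}dd^c\psi$. The numbers $\gamma=A^n/(\beta^nL^n)$ and $\underline\theta/n$ tend to $1$ as $\beta\to\infty$. Put
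$$a=\min\{1-1/\beta,\ \gamma(n/\underline\theta)^n\},\qquad\epsilon_\beta=1-a.$$
For large $k$ choose a smooth function $g$ with $(f-a)_+<g\le(f-a)_++1/k$. By \cite[Theorem 4]{Ya} there is $\phi'=\phi+u\in\H$ with
$$\mu_{\phi'}=f'\nu,\qquad f'=a+e^{ku}g.$$
At a maximum point of $u$ we have $f'\le f\le a+g$. So $u\le0$ and $a\le f'\le a+g$.

Let $\ell(x)=x\log(x/a)-x+a$. Since $\Ric(\nu)=\beta(\omega_\phi-\theta)$ and $\phi$ minimizes $J_{\omega_\phi}$, formula (\ref{chen}) gives
$$E(\phi')-E(\phi)\le\int_X(\ell(f')-\ell(f))\,\nu+\beta\,(J_\theta(\phi')-J_\theta(\phi)).$$
The function $\ell$ vanishes at $a$ and increases on $[a,\infty)$, and $\ell(x)\ge\frac12(a-x)^2$ for $x\le a$. So the integral is at most $-\frac12\int(a-f)_+^2\nu+o(1)$ as $k\to\infty$.

By the arithmetic-geometric mean inequality and the choice of $a$,
$$f'\tr_{\omega_{\phi'}}\theta\ge n\gamma^{1/n}f'^{\,1-1/n}\ge n\gamma^{1/n}a^{1-1/n}\ge\underline\theta\,a.$$
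The geodesic from $\phi'$ to $\phi$ lies between $\phi'$ and the linear interpolation, so its initial velocity $w$ satisfies $0\le w\le-u$. By convexity of $J_\theta$,
$$J_\theta(\phi')-J_\theta(\phi)\le-\int_Xw\,(\tr_{\omega_{\phi'}}\theta-\underline\theta)f'\nu\le\underline\theta\int_X|u|e^{ku}g\,\nu\le\frac{\underline\theta}{k}\int_Xg\,\nu.$$
Letting $k\to\infty$ we get $\frac12\int(a-f)_+^2\nu\le E(\phi)-\inf E$. This implies the claim, since $(1-f)_+\le\epsilon_\beta+(a-f)_+$.

If $\phi$ lies on a geodesic, approximate the density of $\mu_\phi$, boundedly and almost everywhere, by smooth positive probability densities. Suitably normalized, the corresponding solutions $\phi_j\in\H$ of Yau's equation converge uniformly to $\phi$ (\cite{Ko}). Then $E(\phi_j)\to E(\phi)$ and the inequality passes to the limit. In particular $E(\phi)\ge\inf E$.
\end{proof}

\section{Peak functions and peak sections}
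In this section $\tpsi$ is a smooth metric on $A$ whose curvature $\tom$ is K\"ahler, with $\Ric(\tom^n)\ge-16\tom$. Put $\tnu=\tom^n/A^n$. Balls are taken with respect to $\tom$. By the Bishop--Gromov inequality,
\begin{equation}\label{BG}
\tnu(B(x,R))\le C_ne^{C_nR}\,\tnu(B(x,1)).
\end{equation}
It is essential that the first lemma needs no lower bound on volume.

\begin{lem}\label{peak}
There is $\kappa=\kappa(n)\in(0,1)$ such that for every $x\in X$ there is a continuous $\tom$-psh function $P$ with the following properties: $0\le P\le\kappa$, $P=0$ outside $B(x,2)$, and $P=\kappa$ on at least three quarters of the measure of $B(x,1)$.
\end{lem}

\begin{proof}
By \cite{ChC1} there is a smooth function $0\le h\le1$, supported in $B(x,2)$ and equal to $1$ on $B(x,1)$, with $|\Delta h|\le C_n$. Let $P$ be the largest $\tom$-psh function below $\kappa h$. Then $P\ge0$. By \cite{Bm}, $P$ is continuous and its Monge--Amp\`ere measure is $(\tom+\kappa\,dd^ch)^n$ restricted to $\{P=\kappa h\}$. The form $\tom+\kappa\,dd^ch$ is non-negative on this set, so there its top power is at most $(1+\kappa\Delta h/n)^n\tom^n$. Comparing total masses,
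$$\tnu\{P<\kappa h\}\le C_n\kappa\,\tnu(B(x,2)).$$
Now use (\ref{BG}) and take $\kappa$ small.
\end{proof}

For sections $s_0,\dots,s_n$ of $mA$ let
$$j(s_0,\dots,s_n)=s_0^{n+1}\,d(s_1/s_0)\wedge\dots\wedge d(s_n/s_0)\in H^0(K+(n+1)mA).$$
This is alternating and multilinear, and $|j|^2_{\tpsi}=|j|^2e^{-(n+1)m\tpsi}$ is a volume form. The next lemma is a local partial $C^0$ estimate in the spirit of \cite{DS} and \cite{LS}. It is proved in the appendix.

\begin{lem}\label{sections}
Given $v,\tau>0$ there are $m_0$ and $C$, depending only on $n,A^n,v,\tau$, with the following property. Suppose $\tnu(B(x,1))\ge v$ and $m\ge m_0$. Then for all $y\in B(x,1)$ outside a set of measure $\tau\,\tnu(B(x,1))$:
\begin{enumerate}
\item for $P$ as in Lemma \ref{peak}, there is $s\in H^0(mA)$ with
$$\tfrac1m\log|s(y)|^2_{\tpsi}=\tfrac12P(y),\qquad \tfrac1m\log|s|^2_{\tpsi}\le\tfrac\kappa2\mathbf 1_{B(x,3)}+\tfrac\kappa{16}\ \text{ on }X;$$
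\item there are $s_0,\dots,s_n\in H^0(mA)$ with $\int|s_a|^2_{\tpsi}\,\tnu\le C$ and $|j(s_0,\dots,s_n)|^2_{\tpsi}\ge C^{-1}\tnu$ at $y$.
\end{enumerate}
\end{lem}

\section{Non-collapsing along geodesics}
\subsection{Choice of constants}
Fix a small $\tau\in(0,\frac14)$. We make the following choices, in this order.
\begin{itemize}
\item Choose $\beta$ and $\delta\le\tau$ with $\epsilon_\beta+\sqrt{2\delta}\le\tau/2$.
\item Fix $\phi_0\in\H$ with $E(\phi_0)\le\inf E+\delta$.
\item Choose an integer $p$, larger than a constant depending on $n$, such that every $dd^c\psi(\phi_0)$-psh function $w$ satisfies
\begin{equation}\label{p}
\int_Xe^{pw}\nu_{\phi_0}\le1\quad\Longrightarrow\quad\sup_Xw\le\min(\tau,\kappa/8).
\end{equation}
This holds for all large $p$. Indeed, by $L^1$ compactness and Hartogs' lemma, for each $\epsilon>0$ the sets $\{w>\sup w-\epsilon\}$ have measure bounded below independently of $w$.
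\item Put $v=e^{-\kappa p}$. Choose a multiple $m\ge2p$ of $p$ which is at least the number $m_0(v,\tau)$ of Lemma \ref{sections}. Put $N=\dim H^0(mA)$.
\end{itemize}
Now let $\phi_1\in\H$ be \emph{any} metric with $E(\phi_1)\le\inf E+\delta$. All constants in this section are independent of $\phi_1$. Along the geodesic $\phi_t$ we have
\begin{equation}\label{flat}
\inf E\le E(\phi_t)\le\inf E+\delta.
\end{equation}
Let $\phi_t'$ be a smooth strictly psh family with the same endpoints, and put
$$\psi_t=\psi(\phi_t'),\qquad\alpha_t=dd^c\psi_t,\qquad\nu_t=\nu_{\phi'_t},\qquad\hat\nu_t=e^{\psi_t-\beta\phi_t}.$$
The family $\psi_t$ is smooth, and psh by Theorem \ref{pos}(1). We take $\phi'$ so close to $\phi$ that, by Proposition \ref{good},
\begin{equation}\label{TV}
\tfrac12\nu_t\le\hat\nu_t\le2\nu_t,\qquad\|\mu_t-\nu_t\|_{L^1}\le2\tau,\qquad\|\mu_t-\hat\nu_t\|_{L^1}\le2\tau.
\end{equation}
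Note that $\hat\nu_t=\nu_t$ for $t=0,1$. We often omit the subscript $t$.

\subsection{The barrier}
For $s\in H^0(mA)$ write $w_s=\frac1m\log|s|^2_{\psi}$. On each slice define
\begin{align*}
V&=\max\Big(0,\ \sup\Big\{w_s:\int_Xe^{pw_s}\nu\le1\Big\}\Big),\\
V^\flat&=\max\Big(0,\ \sup\Big\{w_s:\int_Xe^{pw_s}\nu\le1,\ \sup_Xw_s\le\kappa\Big\}\Big).
\end{align*}
Both functions are continuous on $[0,1]\times X$ and $\alpha$-psh on each slice, and $0\le V^\flat\le\min(V,\kappa)$.

The family $\psi+V$ is psh. This is Theorem \ref{pos}(2) with $l=m/p$, $F=(p-1)A+\beta L$ and $\xi=(p-1)\psi+\beta\phi'$. Moreover
\begin{equation}\label{mean}
\int_Xe^{pV}\nu\le1+N.
\end{equation}
To see this, put $q=2p/m\le1$. Among the bases $s_1,\dots,s_N$ with $\int|s_a|^q_\psi\,\nu\le1$ for all $a$, choose one whose determinant has maximal modulus. By Cramer's rule, any $s$ with $\int|s|_\psi^q\,\nu\le1$ has coefficients of modulus at most $1$ in this basis. So $e^{pw_s}=|s|_\psi^q\le\sum|s_a|_\psi^q$, which gives (\ref{mean}).

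For a continuous function $W$ on a slice, let $\mathcal T(W)$ be the $\alpha$-psh solution $u$ of
$$(\alpha+dd^cu)^n=e^{16u-W}\alpha^n.$$
We have $\mathcal T(0)=0$, and $W\le W'+c$ implies $\mathcal T(W)\le\mathcal T(W')+c/16$. We use this operator twice.

First put $u^\sharp=\mathcal T(V)\ge0$. Up to a constant, $16(\psi+u^\sharp)$ solves the equation of Theorem \ref{pos}(1) with $\xi=14\psi+(\psi+V)+\beta\phi'$. Hence $\psi+u^\sharp$ is a continuous psh family. By the Cauchy--Schwarz inequality and (\ref{mean}),
\begin{equation}\label{mean2}
\int_Xe^{u^\sharp}\nu\le\int_Xe^{8u^\sharp}\nu\le\Big(\int_Xe^{16u^\sharp-V}\nu\Big)^{1/2}\Big(\int_Xe^V\nu\Big)^{1/2}\le\sqrt{1+N}.
\end{equation}

Second, let $\kappa_1\in(0,\kappa)$ be a constant depending only on $n$, to be fixed in Lemma \ref{window}. Choose a smooth function $W$ on $[0,1]\times X$ with
$$V^\flat\le W\le V^\flat+\kappa_1,\qquad dd^cW_t\ge-2\alpha_t\ \text{ on each slice}.$$
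It is obtained by regularizing $V^\flat$ on finitely many slices and using a partition of unity in $t$. Put
$$u=\mathcal T(W),\qquad\tpsi=\psi+u,\qquad\tom=\alpha+dd^cu,\qquad\tnu=e^{16u-W}\nu.$$
These are smooth in $(t,x)$, and
\begin{equation}\label{ubounds}
0\le u\le\kappa/8,\qquad\nu\le e^2\tnu,\qquad u\le u^\sharp+\kappa_1.
\end{equation}
On each slice $\Ric(\tnu)=\beta\omega_{\phi'}+15\alpha+dd^cW-16\tom\ge-16\tom$, so Section 4 applies. We measure collapsing by the continuous function
$$\vartheta(t,x)=\tnu_t\big(B_{\tom_t}(x,1)\big).$$

\begin{lem}\label{window}
For a suitable $\kappa_1=\kappa_1(n)$ the following hold.
\begin{enumerate}
\item At $t=0$ we have $\vartheta>v$ and $u^\sharp\le\tau$.
\item If $\vartheta(t,x)=v$, then $u^\sharp(t,x)\ge2\kappa_1$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose $\vartheta(t,x)\le v$, and let $P$ be given by Lemma \ref{peak}. Any function $w\le\frac\kappa2\mathbf 1_{B(x,3)}-\frac\kappa{16}$ satisfies, by (\ref{BG}) and (\ref{ubounds}),
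\begin{equation}\label{admissible}
\int_Xe^{pw}\nu\le e^{-p\kappa/16}\big(1+C_ne^{p\kappa/2}v\big)\le1,
\end{equation}
since $v=e^{-\kappa p}$ and $p$ is large.

The function $w=P/2+u-\kappa/4$ is of this kind. It is $\alpha$-psh and $\sup w\ge\kappa/4$. By (\ref{p}) this is impossible at $t=0$. Also $V\le\tau$ at $t=0$ by (\ref{p}), so $u^\sharp\le\tau$ there. This proves (1).

Now let $\vartheta(t,x)=v$. For at least half of the points $y\in B(x,1)$, measured by $\tnu$, we have $P(y)=\kappa$ and Lemma \ref{sections}(1) applies. After multiplying the resulting section by $e^{-m\kappa/8}$ we obtain $s$ with
$$w_s\le\tfrac\kappa2\mathbf 1_{B(x,3)}-\tfrac\kappa{16},\qquad w_s(y)\ge\tfrac\kappa4.$$
By (\ref{admissible}), $s$ is a competitor in the definition of $V^\flat$. So $W\ge\kappa/4$ on half of $B(x,1)$. Next, by the arithmetic-geometric mean inequality,
$$\Delta_{\tom}u=n-\tr_{\tom}\alpha\le n\big(1-e^{-(16u-W)/n}\big)\le16u-W.$$
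Thus $(16-\Delta_{\tom})u\ge W\ge0$. Write the resolvent as the Laplace transform of the heat kernel, and use the Li--Yau lower bound for the latter. This gives
$$u(x)\ge\frac{c_n}{\tnu(B(x,1))}\int_{B(x,1)}W\,\tnu\ge\frac{c_n\kappa}8,$$
with $c_n\in(0,1)$ depending only on $n$. Take $\kappa_1=c_n\kappa/24$ and apply (\ref{ubounds}).
\end{proof}

\begin{prop}\label{early}
There is $t_0\in(0,1)$, independent of $\phi_1$, such that
$$\mu_{t_0}\{\vartheta(t_0,\cdot)\le v\}\le C_n\tau.$$
\end{prop}

\begin{proof}
Define
$$\sigma=\begin{cases}u^\sharp&\text{where }\vartheta\ge v,\\ \max(u^\sharp,\kappa_1)&\text{where }\vartheta\le v.\end{cases}$$
By Lemma \ref{window}(2), the two expressions agree near $\{\vartheta=v\}$. So $\Psi=\psi+\sigma$ is a continuous psh family. By Lemma \ref{convex},
$$E(\phi_t)+\Theta(t)\ \text{ is convex, where }\ \Theta(t)=\int_X\log^+(e^\sigma\hat\nu_t/\mu_t)\,\mu_t.$$
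By Lemma \ref{window}(1) and (\ref{TV}), $\Theta(0)\le\tau+\int(\nu_0-\mu_0)_+\le3\tau$. By Jensen's inequality and (\ref{mean2}),
$$\Theta(1)\le\log\Big(1+\int_Xe^\sigma\nu_1\Big)\le B:=\log\big(1+e\sqrt{1+N}\big).$$
Take $t_0=\tau/B$. Convexity and (\ref{flat}) give $\Theta(t_0)\le5\tau$.

On the other hand, by (\ref{TV}) we have $\hat\nu\ge e^{-\kappa_1/2}\mu$ outside a set of $\mu$-measure $C_n\tau$. At the remaining points of $\{\vartheta\le v\}$ the integrand of $\Theta$ is at least $\kappa_1/2$. Since $\kappa_1$ depends only on $n$, the claim follows.
\end{proof}

\subsection{Passing to the endpoint}
Let $s_1,\dots,s_N$ be an orthonormal basis of $H^0(mA)$ for $\int|s|^2_{\psi_t}\nu_t$. Put $M=(n+1)m$ and
$$Q_t=\log\sum_{a_0<\dots<a_n}|j(s_{a_0},\dots,s_{a_n})|^2,\quad\theta_t=dd^c\log\sum_a|s_a|^2,\quad\rho_t=\sum_a|s_a|^2_{\psi_t}.$$
Then $Q$ is a smooth family of metrics on $K+MA$. It is the logarithm of the squared norm of $j$, viewed as a holomorphic section of $\Lambda^{n+1}H^0(mA)^*\otimes(K+MA)$. The first factor is Griffiths semi-negative, by Theorem \ref{pos}(3) with $\xi=(m-1)\psi+\beta\phi'$. So $Q$ is psh. By the Cauchy--Binet formula, $e^{Q-M\psi}=a_n\rho^{n+1}\theta^n$ for a constant $a_n>0$.

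\begin{prop}\label{end}
There is $c>0$, independent of $\phi_1$, such that $\theta_1^n\ge c\,\mu_1$ outside a set of $\mu_1$-measure $C_n\tau$.
\end{prop}

\begin{proof}
Consider the volume forms
$$\Omega_t=e^{(Q-M\beta\phi)/(M+1)}=\big(e^{Q-M\psi}\big)^{\frac1{M+1}}\hat\nu^{\frac M{M+1}}=(a_n\theta^n)^{\frac1{M+1}}\big(\rho^{1/m}\hat\nu\big)^{\frac M{M+1}}.$$
We have $\int\theta^n=(mA)^n$ and $\int\rho\,\nu=N$. So H\"older's inequality gives $\log(1+\int\Omega_t)\le C_1$, where $C_1$ is independent of $\phi_1$.

At $t=t_0$, choose a maximal $1$-separated subset of $\{\vartheta>v\}$. The unit balls about its points cover that set, with multiplicity at most $C_n$. Apply Lemma \ref{sections}(2) to these balls. Since $0\le u\le1$, it gives $e^{Q-M\psi}\ge c'\tnu$ on $\{\vartheta>v\}$, outside a set of $\tnu$-measure $C_n\tau$. Combining this with Proposition \ref{early}, (\ref{TV}) and (\ref{ubounds}), we get
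\begin{equation}\label{jac}
\Omega_{t_0}\ge e^{-C_2}\mu_{t_0}\quad\text{outside a set of $\mu_{t_0}$-measure }C_n\tau.
\end{equation}
Here $c'$ and $C_2$ are independent of $\phi_1$.

For $D>0$ the family $\Psi=(Q+\beta\phi)/(M+1)+Dt$ on $K+\beta L$ is continuous and psh. By Lemma \ref{convex},
$$E(\phi_t)+\int_X\log^+(e^{Dt}\Omega_t/\mu_t)\,\mu_t$$
is convex. Let $R=\{\Omega_1>e^{-D}\mu_1\}$. The integral is at most $C_1$ at $t=0$, and at most $C_1+D\mu_1(R)$ at $t=1$. With (\ref{flat}) and (\ref{jac}) we obtain
$$(1-C_n\tau)(Dt_0-C_2)\le\delta+C_1+t_0D\,\mu_1(R).$$
Choose $D$ with $\delta+C_1+C_2\le\tau t_0D$. Then $\mu_1(R)\ge1-C_n\tau$. Finally, $\rho_1^{1/m}\nu_1\le(N/\tau)\mu_1$ outside a set of $\mu_1$-measure $\tau$. At the remaining points of $R$, the last expression for $\Omega_1$ gives $\theta_1^n\ge c\,\mu_1$.
\end{proof}

\section{Limits along the continuity path}
Choose a basis $(e_a)$ of sections of a very ample power $lL$. Put $\phi_*=\frac1l\log\sum|e_a|^2$ and $\chi=dd^c\phi_*$, and normalize $J_\chi(\phi_*)=0$. For $0<\epsilon\le1$ the functional $E+\epsilon J_\chi$ is proper. By \cite{CC2} it has a smooth minimizer $\phi_\epsilon$, and $\omega_\epsilon=dd^c\phi_\epsilon$ solves
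\begin{equation}\label{path}
S(\omega_\epsilon)-\uS=\epsilon\,(\tr_{\omega_\epsilon}\chi-n).
\end{equation}
This is the continuity path of \cite{Ch3}. Since $J_\chi\ge0$, we have $E(\phi_\epsilon)\to\inf E$ as $\epsilon\to0$.

In this section we assume Theorem \ref{nc}, whose proof in Section 7 uses only Section 5. Fix $\eta>0$. For small $\epsilon$ let $H$, $c$ and $\pi$ be given by that theorem for $\omega=\omega_\epsilon$. Write $\theta=\pi^*\omega_{FS}=dd^c\psi_H$, $\phi=\phi_\epsilon$ and $\mu=\mu_\phi$. All constants are independent of $\epsilon$.

\subsection{Two auxiliary equations}
For large $\lambda$, the Aubin--Yau theorem gives metrics $\xi_+$ on $\lambda L+K-H$ and $\xi_-$ on the real class $(\lambda-\epsilon)L-K$, with K\"ahler curvatures $\omega_\pm$, such that
\begin{align*}
\omega_+^n&=\lambda^ne^{-F_+}\omega^n,& F_+&=\log\mu+\lambda\phi-\psi_H-\xi_+,\\
\omega_-^n&=\lambda^ne^{F_-}\omega^n,& F_-&=\log\mu+\epsilon\phi_*+\xi_--\lambda\phi.
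\end{align*}
The $F_\pm$ are functions on $X$. By (\ref{path}) we have $S\ge\uS-n$, and
\begin{equation}\label{lap}
\Delta F_+=\lambda n-S-\tr_\omega\theta-\tr_\omega\omega_+,\qquad\Delta F_-=\tr_\omega\omega_--\lambda n-\uS+n\epsilon.
\end{equation}
The maximum principle and the arithmetic-geometric mean inequality give
$$e^{-F_+}\le1+C/\lambda,\qquad e^{F_-}\le1+C/\lambda.$$
Both functions have $\mu$-integral at least $1-C/\lambda$, because these integrals are intersection numbers. So we may fix $\lambda$ such that the set
$$\G=\{\theta^n\ge c\,\omega^n,\ F_+\le1,\ F_-\ge-1\}$$
has $\mu(\G)\ge1-3\eta$.

The next estimate combines the integration by parts of \cite{CC1} with the Chern--Lu inequality, as is done in \cite{BJT}. The weight $F_+$ replaces the usual entropy bound.

\begin{lem}\label{schwarz}
Let $T=1+\tr_\omega\theta$. For each $p\ge1$ there is $k=k(n,p)$ such that $\int_XT^pe^{-kF_+}\mu\le C$.
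\end{lem}

\begin{proof}
The form $\Lambda=T\omega-\theta$ satisfies $0\le\Lambda\le T\omega$. It is divergence free, because $\theta$ is closed. We have $\Ric=\lambda\omega-\theta-\omega_+-dd^cF_+$. So the Chern--Lu inequality gives
$$\Delta\log T\ge\frac{\langle\Ric,\theta\rangle}T-C_nT\ge\frac{\langle dd^cF_+,\Lambda\rangle}T-\Delta F_+-C_nT-\tr_\omega\omega_+.$$
Put $w=T^pe^{-kF_+}$. Then $p\,\p\log(w/T)=(p-1)\p\log w-k\,\p F_+$. Integrating by parts,
$$p\int_X\frac wT\langle dd^cF_+,\Lambda\rangle\,\mu=\int_Xw\Big(k|\p F_+|^2_*-(p-1)\operatorname{Re}\langle\p\log w,\p F_+\rangle_*\Big)\mu,$$
where $\langle\cdot,\cdot\rangle_*$ is the semi-definite product on $1$-forms defined by $\Lambda/T$. Since $|\cdot|_*\le|\cdot|$, the right side is at least $-\int w|\p\log w|^2\mu$ when $k\ge p^2$. Hence
\begin{align*}
0=\int_X\Delta w\,\mu&=\int_Xw\big(|\p\log w|^2+p\Delta\log T-k\Delta F_+\big)\mu\\
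&\ge\int_Xw\big(-(k+p)\Delta F_+-pC_nT-p\tr_\omega\omega_+\big)\mu.
\end{align*}
By (\ref{lap}), $-\Delta F_+\ge T+\tr_\omega\omega_+-C$. For $k$ large we get $\int wT\mu\le C\int w\mu$. So at least half of the integral of $w$ comes from $\{T\le2C\}$, where $w$ is bounded.
\end{proof}

We also need a local estimate. For $g=0$ it is due to Chen and Cheng (\cite{CC1}), and the appendix adapts their proof.

\begin{lem}\label{local}
There is $q=q(n)$ with the following property. Let $\omega$ be a K\"ahler metric on a ball in $(\C^n,\omega_0)$, and $g$ a smooth psh function. Suppose $h=\log(\omega^n/\omega_0^n)+g$ has constant Laplacian $\Delta_\omega h$. Then on a smaller ball, $\tr_\omega\omega_0$ and all derivatives of $\omega$ are bounded in terms of $|\Delta_\omega h|$, the $C^k$ norms of $g$, and the $L^q$ norms of $\tr_\omega\omega_0$ and $\tr_{\omega_0}\omega$.
\end{lem}

\subsection{Convergence on a covering}
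Let $\epsilon_i\to0$, and attach the index $i$ to the objects above. Let $[x_0:\dots:x_n]$ be coordinates on $\P^n$.

\begin{prop}\label{piece}
Let $\Gamma_i\subset X$ be hypersurfaces of bounded degree. After passing to a subsequence, there are a hypersurface $D\subset\P^n$ containing the hyperplanes $\{x_a=0\}$ and $\{x_a=x_b\}$, a finite unramified covering $\hat\pi:Z\to\P^n\setminus D$, and holomorphic maps $f_i$ such that:
\begin{enumerate}
\item for every open $O\Subset\P^n\setminus D$ and large $i$, the map $f_i$ is an isomorphism over $O$ from $\hat\pi^{-1}(O)$ onto $\pi_i^{-1}(O)$, and $\pi_i^{-1}(O)$ is disjoint from $\Gamma_i$;
\item on a union $Z^+$ of components of $Z$, the metrics $f_i^*\omega_i$ converge smoothly on compact sets to a K\"ahler metric of scalar curvature $\uS$ and volume at least $(1-3\eta)L^n$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the covering.} Let $D_i$ be the image under $\pi_i$ of the union of the ramification divisor, $\Gamma_i$, and the divisors $\{e_a=0\}$ and $\{e_a=e_b\}$. These hypersurfaces have bounded degree, so we may assume that they converge. The closed positive forms
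$$\gamma_i=\theta_i+\omega_{+,i}+\omega_{-,i}+\epsilon_i\chi$$
have bounded cohomology classes. So we may assume that the currents $(\pi_i)_*\gamma_i$ converge on $\P^n$.

Let $q'=q'(n)$ be large. By Siu's theorem, the set where the limit current has Lelong number at least $1/(2q')$ is a proper algebraic subset. Let $D$ be a hypersurface containing this set, the limit of the $D_i$, and the stated hyperplanes.

Exhaust $\P^n\setminus D$ by smoothly bounded relatively compact domains. Over each of them $\pi_i$ is eventually an unramified covering of degree $H^n$, and there are finitely many such coverings up to isomorphism. A diagonal argument gives $Z$ and $f_i$ satisfying (1). From now on we pull everything back by $f_i$. Then $\theta_i$ becomes the fixed K\"ahler form $\theta=\hat\pi^*\omega_{FS}$.

Call a component of $Z$ \emph{active} if it contains a ball $B\Subset Z$ with $\limsup\mu_i(\G_i\cap B)>0$. Passing to a subsequence, we may replace $\limsup$ by $\liminf$. Let $Z^+$ be the union of the active components. Since $\omega_i^n\le c^{-1}\theta_i^n$ on $\G_i$, the part of $\G_i$ over a small neighbourhood of $D$ has uniformly small $\mu_i$-measure. So it suffices to prove the convergence in (2), and the volume bound will follow.

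\emph{Step 2: a compactness principle.} Work on an active component, with the measure $\theta^n$. The sets $\G_i\cap B$ have measure bounded below. Suppose smooth functions $U_i$ satisfy:
\begin{itemize}
\item $dd^cU_i=\gamma'_i-\gamma_i$, with $\gamma_i'$ closed, positive and of locally bounded mass;
\item the negative parts of $U_i$ are bounded in $L^1_{loc}$;
\item $U_i\le C$ on $\G_i$.
\end{itemize}
We claim that $e^{q'U_i}$ is bounded in $L^1_{loc}$.

Locally $U_i=\sigma_i'-\sigma_i+h_i$, where $\sigma_i,\sigma_i'$ are psh potentials of $\gamma_i,\gamma_i'$ which are bounded in $L^1$, and $h_i$ is pluriharmonic. By the second condition $h_i$ is locally bounded below. By the third condition and Harnack's inequality, applied along chains of balls starting from $B$, it is locally bounded. Thus $U_i\le C-\sigma_i$ locally. Every limit of the $\sigma_i$ has Lelong numbers less than $1/(2q')$, by the choice of $D$. The claim now follows from Skoda's integrability theorem and the semicontinuity theorem of \cite{DK}.

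\emph{Step 3: $L^q$ bounds.} We drop the index $i$. The function $U=F_+-F_-$ is bounded below, is at most $2$ on $\G$, and has $dd^cU=2\lambda\omega-\gamma$. The masses are controlled by intersection numbers with $H^{n-1}$. By Step 2, and since $F_-\le C$, the function $e^{q'F_+}$ is bounded in $L^1_{loc}$. Now $\theta^n\le CT^n\mu$. So Lemma \ref{schwarz} and the Cauchy--Schwarz inequality bound $T$ in $L^p_{loc}$, for any prescribed $p=p(n)$, provided $q'$ is large.

Next take $U=\log(\omega^n/\theta^n)-F_-$. Then $U\ge-n\log T-C$, and $U\le C$ on $\G$. Since $\Ric(\theta^n)=(n+1)\theta$,
$$dd^cU=\lambda\omega+(n+2)\theta+\omega_+-\gamma.$$
By Step 2, $\omega^n/\theta^n\le Ce^U$ is bounded in $L^{q'}_{loc}$. Finally $\tr_\theta\omega\le CT^{n-1}\omega^n/\theta^n$. So for suitable $p$ and $q'$, both $\tr_\omega\theta$ and $\tr_\theta\omega$ are bounded in $L^q_{loc}$, with $q$ as in Lemma \ref{local}.

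\emph{Step 4: convergence.} On a ball in $Z^+$ the holomorphic functions $e_a/e_b$, $a\ne b$, omit the values $0$ and $1$. Choose $b$ such that all of them have modulus at most $1$ at the centre. By Schottky's theorem they are bounded on a smaller ball. So $g=\frac\epsilon l\log\sum_a|e_a/e_b|^2$ is a potential for $\epsilon\chi$ which tends to $0$ smoothly. Equation (\ref{path}) says that
$$\Delta_\omega\big(\log(\omega^n/\omega_0^n)+g\big)=n\epsilon-\uS.$$
By Lemma \ref{local}, a subsequence converges smoothly on compact subsets of $Z^+$. The limit is a K\"ahler metric with scalar curvature $\uS$.
\end{proof}

\section{Proof of the main theorems}
\begin{proof}[Proof of Theorem \ref{nc}]
Apply Section 5 with $\phi_1$ a potential of $\omega$, and put $H=mA$. For $g\in U(N)$, let $\pi_g$ be the rational map to $\P^n$ given by the first $n+1$ members of the rotated basis $g\cdot(s_a)$. For almost every $g$ it is a morphism, and it is then finite because $H$ is ample.

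The unitary group acts transitively on pairs consisting of a point of $\P^{N-1}$ and an $n$-plane through it. So for fixed $x$, the ratio $(\pi_g^*\omega_{FS})^n/\theta_1^n$ at $x$ is a function of $g$ whose distribution depends only on $n$ and $N$. It is almost surely positive. Hence it is at least some $c'(n,N,\tau)>0$ with probability $1-\tau$. By Fubini's theorem there is a finite morphism $\pi_g$ for which the ratio is at least $c'$ outside a set of $\mu_1$-measure $2\tau$. Combine this with Proposition \ref{end}, and choose $\tau$ so that the total exceptional measure $C_n\tau$ is at most $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\epsilon_i\to0$ and $\omega_i=\omega_{\epsilon_i}$. Apply Proposition \ref{piece} successively with $\eta=1/k$ for $k=4,5,\dots$, and pass to a diagonal subsequence. We obtain $\pi_{k,i}$, $D_k$, $Z_k\supset Z_k^+$ and $f_{k,i}$. At stage $k$ we take
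$$\Gamma_i=\bigcup_{j<k}\pi_{j,i}^{-1}(D_j),$$
which has bounded degree. By the Riemann existence theorem, each component of $Z_k$ is a smooth quasi-projective variety. It remains to remove the overlaps.

Let $Z'$ be a component of $Z_k^+$, and let $j<k$. The maps $\pi_{j,i}\circ f_{k,i}$ omit $D_j$, so the ratios of their coordinates omit $0$ and $1$. By Schottky's theorem they form a normal family, and we may assume that they converge to a map $Z'\to\P^n$. By Hurwitz's theorem its image either lies in $D_j$ or is disjoint from $D_j$.

In the first case, $f_{k,i}(K')\cap f_{j,i}(K'')=\emptyset$ for all compact sets $K'\subset Z'$, $K''\subset Z_j$ and all large $i$. In the second case, after passing to a subsequence, there is one component $Z''$ of $Z_j$ which \emph{absorbs} $Z'$. By this we mean that for each compact $K'\subset Z'$ there is a compact $K''\subset Z''$ with $f_{k,i}(K')\subset f_{j,i}(K'')$ for large $i$. A further diagonal argument arranges this alternative for all $Z'$ and $j$.

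Let $Y$ be the disjoint union of those components of the $Z_k^+$ which are not absorbed by a component of an earlier $Z_j^+$. Let $\omega_Y$ be the limit metric on it. Compact subsets of distinct components of $Y$ eventually have disjoint images. This gives (1) and (3), and also $\int_Y\omega_Y^n\le L^n$. Absorption is transitive, so every component of $Z_k^+$ either belongs to $Y$ or is absorbed by a component of $Y$. Hence $\int_Y\omega_Y^n\ge(1-3/k)L^n$ for every $k$, which proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Otherwise the conclusion fails along sequences $\epsilon_i\to0$ and $r_i\to0$. Pass to a subsequence converging as in Theorem \ref{main}, and choose a compact set $K'\subset Y$ whose complement has volume less than $\eta/2$. On $f_i(K')$ the curvature is bounded and the injectivity radius is bounded below. This is a contradiction.
\end{proof}

\section{Further Discussions}
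\begin{prob}
Is $(Y,\omega_Y)$ independent of the minimizing sequence, up to removing analytic subsets? Together with Theorem \ref{main}, this would give a Jordan--H\"older theorem for polarized manifolds, extending the uniqueness theorem of \cite{CS}.
\end{prob}

\begin{prob}
Can $Y$ have infinitely many components? When there are finitely many, do they form the central fibre of a degeneration with real polarization, carrying metrics of Poincar\'e type, as in the example of \cite{TZ}?
\end{prob}

\begin{prob}
Does Theorem \ref{main} have an analogue for K\"ahler classes which are not rational? Lemma \ref{convex} and Proposition \ref{good} make no use of global sections. The polarization enters essentially through the finite dimensional bound (\ref{mean}).
\end{prob}

\appendix
\section{Two technical lemmas}
\subsection{Proof of Lemma \ref{sections}}
Constants depend only on $n,A^n,v,\tau$. We use the following result, \cite[Theorem 1.4]{LS}. For each $\epsilon'>0$ there is $\epsilon>0$ with this property: if a K\"ahler manifold has $\Ric>-\epsilon$ and $B(y,1/\epsilon)$ is $\epsilon$-close to the Euclidean ball in the Gromov--Hausdorff sense, then $B(y,1)$ has a holomorphic chart which is an $\epsilon'$-Gromov--Hausdorff approximation to its image, and a K\"ahler potential within $\epsilon'$ of the squared distance from $y$.

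\emph{Charts.} In a non-collapsed Ricci limit space the singular set has measure zero, and volume converges (\cite{ChC2}). By compactness there is $r>0$ such that the above result applies at scale $r$ at all points of $B(x,1)$, outside a fraction $\tau/2$ of its measure. So these points are covered by a bounded number of sets $\{|z|<r/8\}$, where $z:U\to\{|z|<r/2\}$ is a biholomorphism from an open set $U\subset B(x,2)$. On $U$ we have $\tom=dd^c\varphi$ with $|\varphi|\le C$. The Cheng--Yau gradient estimate gives $dd^c|z|^2\le C\tom$.

Let $dV$ be Lebesgue measure in such a chart. The function $\varrho=16\varphi-\log(\tnu/dV)$ is psh and bounded above, and $\int_Ue^{-\varrho}dV\le C$. So $\varrho$ is bounded in $L^1(dV)$. The Chern--Levine--Nirenberg inequality gives $\int_{\{|z|<r/8\}}|\varrho|\,\tnu\le C$. After discarding a further fraction $\tau/2$ of $B(x,1)$, we may assume that $y$ lies in such a chart, with $|z(y)|<r/8$ and $\tnu\le C\,dV$ at $y$.

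\emph{Extension.} Let $P$ be as in Lemma \ref{peak}, or $P=0$. The metric $\Phi=m(\tpsi+P/2)$ has curvature at least $m\tom/2$. Apply the Ohsawa--Takegoshi theorem on $U$ with the weight $\Phi+\varrho$. It gives a holomorphic section $g$ of $mA$ over $U$ with
$$|g(y)|^2_\Phi=1,\qquad\int_U|g|^2_\Phi\,\tnu\le C.$$
Let $\zeta$ be a cut-off function of $z$, supported in $U$ and equal to $1$ on $\{|z|\le r/4\}$. Put $\Phi'=\Phi+(n+1)\zeta\log(|z-z(y)|^2/r^2)\le\Phi$. For large $m$ we have $dd^c\Phi'+\Ric(\tnu)\ge m\tom/4$.

Let $\|\cdot\|$ be the $L^2$ norm defined by $\Phi'$ and $\tnu$. Let $\mathcal O$ be the space of holomorphic sections of finite norm, and $\Pi$ the orthogonal projection onto it. By H\"ormander's theorem there is $w\perp\mathcal O$ with $\pb w=g\,\pb\zeta$, and every section $f$ of finite norm satisfies
\begin{equation}\label{horm}
\|(1-\Pi)f\|\le C_nm^{-1/2}\|\pb f\|.
\end{equation}
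The section $s=\zeta g-w$ is holomorphic. It has the same $1$-jet as $g$ at $y$, because $\|w\|<\infty$.

\emph{Decay.} Let $h=b\,d(x,\cdot)$, with $b=b(n)$ large, and let $\varepsilon=C_nb\,m^{-1/2}$. For $f'\in\mathcal O$, (\ref{horm}) gives $\|(1-\Pi)e^{-h}f'\|\le\varepsilon\|e^{-h}f'\|$. The positive operator $\Pi e^{-h}$ is invertible on the finite dimensional space $\mathcal O$. So for large $m$, each $f\in\mathcal O$ is within $2\varepsilon\|f\|$ of some $e^{-h}f'$ with $f'\in\mathcal O$. Since $e^hw\perp e^{-h}f'$, we get $\|\Pi(e^hw)\|\le2\varepsilon\|e^hw\|$. Now (\ref{horm}) applied to $e^hw$ gives
$$\|e^hw\|\le3\varepsilon\|e^hw\|+C\|e^hg\,\pb\zeta\|.$$
Hence, for large $m$,
\begin{equation}\label{agmon}
\int_X|s|^2_{\tpsi}\,e^{-mP/2}\,e^{2h}\,\tnu\le C.
\end{equation}
We have $\Delta|s|^2_{\tpsi}\ge-mn|s|^2_{\tpsi}$. By Moser iteration under a lower Ricci bound, the value of $|s|_{\tpsi}^2$ at a point $y'$ is at most $C_nm^{C_n}$ times its average over $B(y',1)$. By (\ref{BG}), this ball has measure at least $C_n^{-1}e^{-C_nd(x,y')}v$. For $b$ large, (\ref{agmon}) therefore gives
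$$|s(y')|^2_{\tpsi}\le Cm^{C_n}\exp\Big(\frac m2\sup_{B(y',1)}P\Big).$$
This proves (1) for large $m$.

For (2), take $P=0$ and apply the construction to $g$ and to $(z_a-z_a(y))g$, $1\le a\le n$. The resulting sections have bounded $L^2$ norms. At $y$ their Jacobian is $g^{n+1}dz_1\wedge\dots\wedge dz_n$, and $dV\ge C^{-1}\tnu$ there. \qed

\subsection{Proof of Lemma \ref{local}}
We have $\Ric=dd^cg-dd^ch\ge-dd^ch$. Since $\Delta h$ is constant, the Bochner formula gives, in an $\omega$-unitary frame,
$$e^{-h/2}\Delta\big(e^{h/2}|\p h|^2\big)\ge\big|h_{ij}+\tfrac12h_ih_j\big|^2+|h_{i\bar j}|^2+\tfrac12(\Delta h)|\p h|^2.$$
For $T=\tr_\omega\omega_0$, the Chern--Lu formula gives $\Delta T\ge\langle\Ric,\omega_0\rangle\ge-|h_{i\bar j}|\,T$. So $u=e^{h/2}|\p h|^2+T$ satisfies
$$\Delta u\ge-C(1+e^{-h/2}T)\,u.$$
Put $b=1+T+\tr_{\omega_0}\omega$. Then $e^{\pm h}\le Cb^n$. Multiply the inequality by $\zeta^2u^{r-1}$, where $\zeta$ is a cut-off function and $r\ge2$, and integrate by parts against $\omega^n$. In terms of the Euclidean gradient and measure, we obtain for some $k=k(n)$
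$$\int b^{-k}|\nabla(\zeta u^{r/2})|^2\le Cr^2\int b^k(\zeta^2+|\nabla\zeta|^2)\,u^r.$$
Choose $\gamma=\gamma(n)>0$ so small that $W^{1,2-\gamma}$ embeds in $L^{2+2\gamma}$. If $q$ is large, H\"older's inequality gives
$$\|\zeta u^{r/2}\|_{L^{2+2\gamma}}\le Cr\,\big\|(\zeta+|\nabla\zeta|)u^{r/2}\big\|_{L^{2+\gamma}}.$$
Moser iteration and the usual interpolation now bound $\sup u$ on a smaller ball in terms of $\int u^{1/2}$. To control this integral, multiply the equation for $h$ by $\zeta^2e^{h/2}$ and integrate by parts. This gives
$$\int\zeta^2e^{h/2}|\p h|^2\omega^n\le C\int e^{h/2}(1+T)\,\omega^n\le C,$$
and H\"older's inequality then bounds $\int u^{1/2}$.

Thus $T\le C$ and $|\nabla e^{h/4}|^2\le Cb$. As $q>n$, Morrey's inequality bounds $e^{h/4}$. Hence $C^{-1}\omega_0\le\omega\le C\omega_0$, and $h$ is Lipschitz. The $C^{2,\alpha}$ estimate for the complex Monge--Amp\`ere equation (\cite{Wa}) bounds $\omega$ in $C^\alpha$. Schauder estimates, applied alternately to $h$ and to a potential of $\omega$, give the remaining derivatives. \qed

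\end{document}
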